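\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,sectsty,hyperref}
\allsectionsfont{\centering}
\setlist[enumerate]{label=(\roman*)}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{hyp}[lem]{Hypothesis}
\newtheorem{notation}[lem]{Notation}
\newtheorem{rmk}[lem]{Remark}

\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\R}{\mathbf{R}}
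\newcommand{\sR}{{}^*\mathbf{R}}
\newcommand{\Ce}{\mathbf{C}}
\newcommand{\No}{\mathbf{N}}
\newcommand{\Ze}{\mathbf{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\irr}{\mathrm{Irr}}
\newcommand{\bl}{\mathrm{bl}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\wh}[1]{\widehat{#1}}

\title{\huge\bf Brauer--Lusztig blocks and $e$-Harish-Chandra series for all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every finite reductive group $\bG^F$ defined over $\mathbb{F}_q$ and every $e\geq1$, the $e$-Harish-Chandra series partition the irreducible characters. We then show that each series lies in a single $\ell$-block whenever $\ell$ divides $\Phi_e(q)$. Rossi's description of Brauer--Lusztig blocks therefore holds for all groups and all non-defining primes, bad primes included. The proofs treat all types at once. As an application, we derive Rossi's $e$-local formula for the number of characters in a block, for all non-defining primes, from the blockwise Alperin Weight Conjecture.
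\end{abstract}

\tableofcontents

\section{Introduction}

To test a local-global counting conjecture on a finite group, one first needs to know how its characters fall into $\ell$-blocks. For finite reductive groups in non-defining characteristic, the answer is expected to come from generalised Harish-Chandra theory. This expectation has two parts: the $e$-Harish-Chandra series should partition the irreducible characters, and for suitable $e$ each series should lie in one block. Both are known under restrictions on the group, the prime or the characters. We prove both in general.

\subsection{$e$-Harish-Chandra series and blocks}

Throughout, $\bG$ is a connected reductive group over $\overline{\mathbb{F}}_p$, $F$ is the Frobenius endomorphism of an $\mathbb{F}_q$-structure on $\bG$, and $(\bG^*,F^*)$ is dual to $(\bG,F)$. Let $\ell\neq p$ be a prime. A \emph{Brauer--Lusztig block} is a non-empty set
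\[\E(\bG^F,B,[s]):=\irr(B)\cap\E(\bG^F,[s]),\]
where $B$ is an $\ell$-block of $\bG^F$ and $\E(\bG^F,[s])$ is the rational Lusztig series of a semisimple $s\in\bG^{*F^*}$.

Rossi \cite[Theorem A]{Ros22} decomposed these sets into $e$-Harish-Chandra series, for $e$ the order of $q$ modulo $\ell$, under three assumptions. The first is that $\ell\geq5$ lies in the set $\Gamma(\bG,F)$ of Cabanes and Enguehard, which excludes the bad primes and the divisors of $|\Ze(\bG)^F:\Ze^\circ(\bG)^F|$ and of its analogue for $\bG^*$. The second is a transitivity condition \cite[Condition 3.3]{Ros22}, verified there when $[\bG,\bG]$ is simply connected. The third is the Mackey formula, which has since been proved by Cotner \cite{Cot26}. Our main result needs none of them.

\begin{theoA}\label{thm:A}
Let $\ell$ be a prime and $e$ a positive integer such that $\ell$ divides $\Phi_e(q)$. Every Brauer--Lusztig block of $\bG^F$ satisfies
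\[\E(\bG^F,B,[s])=\coprod_{(\bL,\lambda)}\E(\bG^F,(\bL,\lambda)),\]
where $(\bL,\lambda)$ runs over the $\bG^F$-classes of $(e,s)$-cuspidal pairs with $\R_\bL^\bG(\bl(\lambda))=B$.
\end{theoA}

The map $\R_\bL^\bG$ on blocks is given by Theorem \ref{thm:C} below, and it is Brauer induction when $\ell\in\Gamma(\bG,F)$. The condition $\ell\mid\Phi_e(q)$ says that $e=e_0\ell^i$, where $e_0$ is the order of $q$ modulo $\ell$ and $i\geq0$. It therefore covers the usual choice of $e$, including the order of $q$ modulo $4$ when $\ell=2$.

Theorem \ref{thm:A} combines two results. The first involves no prime. The relation $\leq_e$ and its transitive closure $\ll_e$ are recalled in Section \ref{sec:pairs}.

\begin{theoA}\label{thm:B}
Let $e\geq1$ and $\chi\in\irr(\bG^F)$.
\begin{enumerate}
\item If $\bL$ is $e$-split, then $\R_\bL^\bG:=\R_{\bL\leq\bP}^\bG$ is independent of the parabolic subgroup $\bP$.
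\item The $e$-cuspidal pairs $(\bL,\lambda)\ll_e(\bG,\chi)$ form one $\bG^F$-class. For each of them, $\sR_\bL^\bG(\chi)$ is a non-zero multiple of the sum of the $\No_\bG(\bL)^F$-conjugates of $\lambda$. In particular $(\bL,\lambda)\leq_e(\bG,\chi)$.
\item The character $\chi$ is $e$-cuspidal if and only if it is $e$-Jordan-cuspidal.
\end{enumerate}
Hence $\irr(\bG^F)$ is the disjoint union of the series $\E(\bG^F,(\bL,\lambda))$, indexed by the $\bG^F$-classes of $e$-cuspidal pairs.
\end{theoA}

Part (i) is a special case of a theorem of Gaitsgory, Rozenblyum and Varshavsky (see \cite{Cot26}); we obtain it along the way. Part (ii) is due to Brou\'e, Malle and Michel for unipotent characters \cite{BMM93}. Further cases of the uniqueness statement, or of the whole of (ii), were obtained in \cite{CE99}, \cite{Eng13}, \cite{KM13}, \cite{Hol22} and \cite[Proposition 4.10]{Ros22}. Uniqueness in general is recorded as an open problem in \cite[Section 3]{Ros24}, where it is shown to imply a generalisation of Webb's conjecture \cite[Theorem A]{Ros24}. Part (ii) also proves the transitivity conjecture of Cabanes and Enguehard \cite[1.11]{CE99} whenever the lower pair is $e$-cuspidal. In (iii), the direct implication is \cite[Proposition 1.10]{CE99}, and cases of the converse are collected in \cite[Remark 2.2 and Section 4]{KM15}.

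\begin{theoA}\label{thm:C}
Suppose that the prime $\ell$ divides $\Phi_e(q)$. Let $\bL$ be an $e$-split Levi subgroup of $\bG$ and $b$ an $\ell$-block of $\bL^F$. There is a unique $\ell$-block $\R_\bL^\bG(b)$ of $\bG^F$ that contains the irreducible constituents of $\R_\bL^\bG(\lambda)$ for all $\lambda\in\irr(b)$. If $\bL^F=\Ce_{\bG^F}(\Ze(\bL)^F_\ell)$, and in particular if $\ell\in\Gamma(\bG,F)$, then $\R_\bL^\bG(b)=b^{\bG^F}$.
\end{theoA}

For $\lambda$ in the Lusztig series of an $\ell'$-element, this was proved for good primes in \cite[Theorem 2.5]{CE99}, and for the usual $e$ and Levi subgroups $\bG$ of simple simply connected groups in \cite[Theorem 3.4]{KM15}. Arbitrary $\lambda$ are treated in \cite[Corollary 4.9]{Ros22} when $5\leq\ell\in\Gamma(\bG,F)$. For bad primes and arbitrary characters, the closest result we know is that of Kessar and Malle \cite[Corollary 2]{KM23}, which builds on \cite{Eng00}. It concerns certain groups with connected centre, is phrased in terms of Jordan correspondents, and leaves an ambiguity between pairs of blocks in type $\mathbf{E}_8$.

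\subsection{An $e$-local counting formula}

Let $\ell\mid\Phi_e(q)$. For a chain $\sigma=\{\bG=\bL_0>\dots>\bL_n\}$ of $e$-split Levi subgroups, set $|\sigma|:=n$ and $\bL(\sigma):=\bL_n$, and write $\bG^F_\sigma$ for its stabiliser. Given an $\ell$-block $B$ of $\bG^F$, let $\kk(B_\sigma)$ count the irreducible characters of $\bG_\sigma^F$ that lie over a block $b$ of $\bL(\sigma)^F$ with $\R_{\bL(\sigma)}^\bG(b)=B$. Set $\kk(B):=|\irr(B)|$ and let $\kk_{\rm c}(B)$ be the number of $e$-cuspidal characters in $B$.

The blockwise Alperin Weight Conjecture \cite{Alp87} states that the number of irreducible Brauer characters in a block of a finite group equals the number of conjugacy classes of its weights. A proof has been announced in the preprint \cite{OAI26}. We use it in the next theorem only.

\begin{theoA}\label{thm:D}
Assume the blockwise Alperin Weight Conjecture and let $e\geq1$. Then
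\[|\E(\bG^F,(\bL,\lambda))|=|\irr(\No_\bG(\bL)^F\mid\lambda)|\]
for every $e$-cuspidal pair $(\bL,\lambda)$. If $\ell\mid\Phi_e(q)$, then every $\ell$-block $B$ of $\bG^F$ satisfies
\[\kk(B)=\kk_{\rm c}(B)+\sum_\sigma(-1)^{|\sigma|+1}\kk(B_\sigma),\]
where $\sigma$ runs over the $\bG^F$-classes of chains of positive length.
\end{theoA}

For the usual $e$, the last formula is \cite[Conjecture 5.2]{Ros22}. We do not prove its refinement by character defects \cite[Conjecture C]{Ros22}. Nor do we prove that $\ll_e$ and $\leq_e$ agree above pairs that are not $e$-cuspidal.

\subsection{Reader's guide}

Section \ref{sec:prelim} lists the results we quote. In Section \ref{sec:HC} we prove Theorem \ref{thm:B}. We first treat groups that admit a very large prime, and then create such a prime by extending the field and applying the Glauberman correspondence. The idea of combining this correspondence with Deligne--Lusztig induction is taken from Digne \cite{Dig99} and Cotner \cite{Cot26}. We need only a congruence, which we prove directly. Section \ref{sec:blocks} contains the proofs of Theorems \ref{thm:C} and \ref{thm:A}. As in the work of Cabanes and Enguehard, the basic tool is Brauer's second main theorem, and Theorem \ref{thm:B} supplies the non-vanishing needed to apply it. Section \ref{sec:count} proves Theorem \ref{thm:D}.

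\section{Preliminaries}\label{sec:prelim}

For blocks we follow \cite{Nav98}. We write $\bl(\chi)$ for the $\ell$-block of $\chi$. The ring $\cO$ is the localisation of the algebraic integers at a maximal ideal containing $\ell$, and $\mathfrak{p}$ is its maximal ideal. For an $F$-stable Levi subgroup $\bL$ we set $Z_\bL:=\Ze(\bL)^F_\ell$.

\subsection{Deligne--Lusztig induction}

Let $\bP=\bL\bU$ be a parabolic subgroup with $F$-stable Levi complement $\bL$, and let $\bY:=\{y\in\bG\mid y^{-1}F(y)\in\bU\}$. For $g\in\bG^F$ and $l\in\bL^F$, let $\tr(g,l)$ be the Lefschetz number of $y\mapsto gyl$ on $\bY$. Deligne--Lusztig induction is determined by
\begin{equation}\label{eq:mult}
|\bG^F||\bL^F|\,\langle\R_{\bL\leq\bP}^\bG(\lambda),\chi\rangle=\sum_{g,l}\tr(g,l)\lambda(l^{-1})\chi(g^{-1})
\end{equation}
for characters $\lambda$ and $\chi$, and $\sR_{\bL\leq\bP}^\bG$ is its adjoint \cite[11.2]{DM91}.

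If $x\in\bG^F$ is an $\ell$-element, then $\Ce^\circ_\bG(x)^F$ is normal of $\ell$-power index in $\Ce_{\bG^F}(x)$. For a class function $\psi$ of $\bG^F$, let $d^x\psi$ be the class function of $\Ce^\circ_\bG(x)^F$ with value $\psi(xy)$ at $\ell$-regular $y$ and value $0$ elsewhere. We write $\E(\bG^F,\ell')$ for the union of the Lusztig series of $\ell'$-elements. For an $F$-stable maximal torus $\bT$, a constituent of $\R_\bT^\bG(\theta)$ lies in $\E(\bG^F,\ell')$ exactly when $\theta$ has order prime to $\ell$.

We use the following standard properties of $\R=\R_{\bL\leq\bP}^\bG$.
\begin{enumerate}[label=(R\arabic*)]
\item If $\bL\leq\bM\leq\bG$, then $\R_{\bM\leq\bQ}^\bG\circ\R_{\bL\leq\bP'}^\bM=\R_{\bL\leq\bP''}^\bG$ for a suitable $\bP''$ \cite[11.5]{DM91}.
\item $\R(\lambda)(1)=\pm|\bG^F:\bL^F|_{p'}\lambda(1)$, with a sign independent of $\lambda$ \cite[12.17]{DM91}.
\item $\R$ maps $\mathbb{Z}\E(\bL^F,[s])$ into $\mathbb{Z}\E(\bG^F,[s])$ \cite[Proposition 15.7]{CE04}.
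\item $\R$ and $\sR$ commute with translation by elements of $\Ze(\bG)^F$. They also commute with multiplication by any class function of $\bG^F$ that depends only on semisimple parts \cite[12.6]{DM91}, and hence with $d^1$.
\item For an $\ell$-element $x\in\bL^F$ we have $d^x\circ\sR=\sR_{\Ce^\circ_\bL(x)\leq\Ce^\circ_\bP(x)}^{\Ce^\circ_\bG(x)}\circ d^x$ \cite[Theorem 21.4]{CE04}.
\item Suppose that $\bG$ is a closed $F$-stable subgroup of a connected reductive group $\bG_1=\bG\Ze^\circ(\bG_1)$, and set $\bL_1:=\bL\Ze^\circ(\bG_1)$. Then Deligne--Lusztig induction and restriction commute with restriction from $\bG_1^F$ to $\bG^F$ and from $\bL_1^F$ to $\bL^F$ \cite[3.3.24 and 3.3.25]{GM20}.
\end{enumerate}
By (R4), every character in $\E(\bG^F,\ell')$ is trivial on $Z_\bG$.

\subsection{$e$-pairs and good primes}\label{sec:pairs}

Write $\bS_{\Phi_e}$ for the Sylow $\Phi_e$-subtorus of an $F$-stable torus $\bS$. A Levi subgroup $\bL$ is \emph{$e$-split} if it is the centraliser of a $\Phi_e$-torus, and then $\bL=\Ce_\bG(\Ze^\circ(\bL)_{\Phi_e})$. An \emph{$e$-pair} $(\bL,\lambda)$ consists of such a subgroup and some $\lambda\in\irr(\bL^F)$. We write $(\bL,\lambda)\leq_e(\bM,\mu)$ if $\bL\leq\bM$ and $\mu$ occurs in $\R_{\bL\leq\bP}^\bM(\lambda)$ for some $\bP$. The transitive closure of $\leq_e$ is $\ll_e$, and its minimal elements are the \emph{$e$-cuspidal} pairs. For such a pair,
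\[\E(\bG^F,(\bL,\lambda)):=\{\chi\in\irr(\bG^F)\mid(\bL,\lambda)\leq_e(\bG,\chi)\}.\]
The pair is \emph{$(e,s)$-cuspidal} if moreover $\lambda\in\E(\bL^F,[s'])$ for a $\bG^{*F^*}$-conjugate $s'$ of $s$.

A character $\chi\in\E(\bG^F,[s])$ is \emph{$e$-cuspidal} if $(\bG,\chi)$ is. It is \emph{$e$-Jordan-cuspidal} if $\Ze^\circ(\Ce^\circ_{\bG^*}(s))_{\Phi_e}=\Ze^\circ(\bG^*)_{\Phi_e}$ and its Jordan correspondent lies over an $e$-cuspidal unipotent character of $\Ce^\circ_{\bG^*}(s)^{F^*}$.

The set $\Gamma(\bG,F)$ is defined in \cite[Definition 2.3]{Ros22}. It contains every prime $\ell\geq7$ that divides none of $p$, $|\Ze(\bG):\Ze^\circ(\bG)|$ and $|\Ze(\bG^*):\Ze^\circ(\bG^*)|$. It is contained in $\Gamma(\bL,F)$ for every $F$-stable Levi subgroup $\bL$.

\begin{lem}\label{lem:good}
Let $\ell\in\Gamma(\bG,F)$.
\begin{enumerate}
\item If $x\in\bG^F$ is an $\ell$-element, then $\bK:=\Ce^\circ_\bG(x)$ is a Levi subgroup, $\bK^F=\Ce_{\bG^F}(x)$ and $x\in\Ze^\circ(\bK)$.
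\item If $\ell\mid\Phi_e(q)$ and $\bL$ is $e$-split, then $\bL=\Ce^\circ_\bG(Z_\bL)$ and $\bL^F=\Ce_{\bG^F}(Z_\bL)$.
\item The functions $d^1\chi$, for $\chi\in\E(\bG^F,\ell')$, form a basis of the class functions supported on the $\ell$-regular elements.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) and (ii) see \cite[Propositions 13.16 and 13.19]{CE04} or \cite[Lemmas 2.5 and 2.6]{Ros22}. Part (iii) follows from the basic set theorem of Geck and Hiss \cite[Theorem 14.4]{CE04}.
\end{proof}

\subsection{Brauer's second main theorem}

The next statement holds for every $\ell\neq p$.

\begin{lem}\label{lem:Brauer}
Let $x\in\bG^F$ be an $\ell$-element and $c$ a block of $\Ce^\circ_\bG(x)^F$. A unique block $\tilde c$ of $\Ce_{\bG^F}(x)$ covers $c$. If $\chi\in\irr(\bG^F)$ and $d^x\chi$ is not orthogonal to $\irr(c)$, then $\bl(\chi)=\tilde c^{\,\bG^F}$.
\end{lem}

\begin{proof}
Uniqueness holds because the index is a power of $\ell$ \cite[Corollary 9.6]{Nav98}. By the second main theorem, $y\mapsto\chi(xy)$ is a linear combination of Brauer characters of $\Ce_{\bG^F}(x)$ whose blocks induce to $\bl(\chi)$. By assumption one of these blocks covers $c$.
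\end{proof}

In particular, $d^1$ commutes with the projections onto blocks, and if $d^x\psi=0$ then $d^x$ annihilates every block component of $\psi$.

\section{$e$-cuspidal pairs and transitivity}\label{sec:HC}

\subsection{Very large primes}

\begin{hyp}\label{hyp:large}
Let $\bH$ be a connected reductive group with a Frobenius endomorphism $F$ over $\mathbb{F}_q$. Let $\ell\in\Gamma(\bH,F)$, let $f$ be the order of $q$ modulo $\ell$, and let $h$ be a positive integer with $2h<\ell$. Assume that:
\begin{enumerate}
\item $\bS^F_\ell\leq\bS_{\Phi_f}$ for every $F$-stable torus $\bS$ of $\bH$;
\item $F$ has at most $h$ orbits on the roots of $\bH$ with respect to any $F$-stable maximal torus;
\item $|\No_\bH(\bM)^F:\bM^F|\leq h$ for every $F$-stable Levi subgroup $\bM$.
\end{enumerate}
\end{hyp}

The block theory in the next proposition is known; compare \cite[Section 5]{BMM93} and \cite[Theorem 4.1]{CE99}. We need above all the two inequalities in (iii). The lower one comes from Brauer's non-vanishing argument for major subsections \cite{Bra68}.

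\begin{prop}\label{prop:large}
Assume Hypothesis \ref{hyp:large}. Let $\chi\in\E(\bH^F,\ell')$ and let $(\bL,\lambda)\ll_f(\bH,\chi)$ be $f$-cuspidal.
\begin{enumerate}
\item For $f$-split $\bM$, the function $\sR_{\bM\leq\bP}^\bH(\chi)$ is independent of $\bP$. The values of $\chi$ lie in a field generated by roots of unity of order prime to $\ell$.
\item The block $\bl(\chi)$ equals $\bl(\lambda)^{\bH^F}$, has defect group $Z_\bL$, and determines $(\bL,\lambda)$ up to $\bH^F$-conjugacy.
\item Let $\nu$ be the sum of the distinct $\No_\bH(\bL)^F$-conjugates of $\lambda$. Then $\sR_\bL^\bH(\chi)=m\nu$ for an integer $m$ with $0<m^2\leq2h$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with two remarks on an $f$-split Levi subgroup $\bM$. First, let $x\in\bM^F$ be an $\ell$-element and $\bK:=\Ce^\circ_\bM(x)$. Lemma \ref{lem:good} (i) and Hypothesis \ref{hyp:large} (i) give $x\in\Ze^\circ(\bK)_{\Phi_f}$. Hence $\bK=\Ce_\bM(\Ze^\circ(\bK)_{\Phi_f})$ is $f$-split.

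Secondly, call $x\in Z_\bM$ \emph{generic} if $\Ce^\circ_\bH(x)=\bM$; then $\Ce_{\bH^F}(x)=\bM^F$. Fix an $F$-stable maximal torus of $\bM$. By Lemma \ref{lem:good} (ii), each root of $\bH$ that is not a root of $\bM$ has a kernel of index at least $\ell$ in $Z_\bM$. Roots in one $F$-orbit have the same kernel in $Z_\bM$, so there are at most $h$ kernels. Since $2h<\ell$, at least half of the elements of $Z_\bM$ are generic.

(i) Let $\bM\leq\bK$ be $f$-split, let $\kappa\in\E(\bK^F,\ell')$ and let $x\in Z_\bM$ be generic. By (R3), the constituents of $\sR_{\bM\leq\bP}^\bK(\kappa)$ lie in $\E(\bM^F,\ell')$, so they are trivial on $x$. Thus (R5) gives
\begin{equation}\label{eq:generic}
d^x\kappa=d^x\,\sR_{\bM\leq\bP}^\bK(\kappa)=d^1\,\sR_{\bM\leq\bP}^\bK(\kappa).
\end{equation}
Independence of $\bP$ follows from Lemma \ref{lem:good} (iii). Every $\ell$-element $x\in\bH^F$ is generic for $\Ce^\circ_\bH(x)$. So \eqref{eq:generic} expresses each value of $\chi$ as the value of a virtual character at an $\ell$-regular element, which proves the second claim.

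(ii) Suppose that $(\bM,\mu)\leq_f(\bK,\kappa)$. By Lemma \ref{lem:good} (iii), the right hand side of \eqref{eq:generic} has a non-zero component in $\bl(\mu)$. Lemma \ref{lem:Brauer} then gives $\bl(\kappa)=\bl(\mu)^{\bK^F}$. By transitivity of block induction, $B:=\bl(\chi)$ equals $\bl(\lambda)^{\bH^F}$.

Set $Z:=Z_\bL$ and $N:=\No_\bH(\bL)^F$, so that $N=\No_{\bH^F}(Z)$ by Lemma \ref{lem:good} (ii). If $x\in\bL^F\setminus Z$ is an $\ell$-element, then $\Ce^\circ_\bL(x)$ is a proper $f$-split Levi subgroup of $\bL$. Hence $d^x\lambda=0$, by (R5) and cuspidality. It follows that $\lambda$ is a character of defect zero of $\bL^F/Z$. Therefore $\bl(\lambda)$ has defect group $Z$, and $\lambda$ is its only irreducible character that is trivial on $Z$ \cite[Theorems 9.10 and 9.12]{Nav98}.

The group $\bL^F=\Ce_{\bH^F}(Z)$ has index prime to $\ell$ in $N$. So $\bl(\lambda)^N$, which is the unique block of $N$ covering $\bl(\lambda)$, has defect group $Z$. By the first main theorem, $B$ has defect group $Z$ and Brauer correspondent $\bl(\lambda)^N$. Thus $B$ determines $(Z,\bl(\lambda))$ up to conjugacy, and this pair determines $\bL=\Ce^\circ_\bH(Z)$ and $\lambda$.

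(iii) Let $\lambda'$ be a constituent of $\sR_\bL^\bH(\chi)$. By (ii), an $f$-cuspidal pair below $(\bL,\lambda')$ is conjugate to $(\bL,\lambda)$. By dimension it is $(\bL,\lambda')$ itself, so $\lambda'$ is $N$-conjugate to $\lambda$. As $\sR_\bL^\bH(\chi)$ is $N$-invariant by (i), it equals $m\nu$ for an integer $m$.

For $g\in\bH^F$, let $K_g$ be its class and let $\omega_\psi(g):=|K_g|\psi(g)/\psi(1)$ for $\psi\in\irr(B)$. A defect class of $B$ contains an $\ell$-regular element $y$ such that $Z$ is a Sylow $\ell$-subgroup of $\Ce_{\bH^F}(y)$ and $\omega_\psi(y)\notin\mathfrak{p}$ for all $\psi\in\irr(B)$. In particular $y\in\bL^F$. Take $\psi$ of height zero and a generic $x\in Z$. Then $|K_{xy}|_\ell=|K_y|_\ell=\psi(1)_\ell$ and $\psi(xy)\equiv\psi(y)$ modulo $\mathfrak{p}$. Hence
\[\omega_\chi(xy)\equiv\omega_\psi(xy)\not\equiv0\pmod{\mathfrak{p}}.\]
Since $\chi(xy)=m\nu(y)$ by \eqref{eq:generic}, we get $m\neq0$.

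Finally, $\nu$ is constant on cosets of $Z$ and vanishes at the elements whose $\ell$-part is outside $Z$. So the $\ell$-section of a generic $x\in Z$ contributes
\[\frac{1}{|\bL^F|}\sum_{y\in\bL^F\ \ell\text{-regular}}m^2|\nu(y)|^2=\frac{m^2\langle\nu,\nu\rangle}{|Z|}\geq\frac{m^2}{|Z|}\]
to $\langle\chi,\chi\rangle=1$. Generic elements that are conjugate in $\bH^F$ are conjugate under $N/\bL^F$. They therefore give at least $|Z|/2h$ distinct sections, and $m^2\leq2h$.
\end{proof}

\subsection{Base change}

\begin{notation}\label{not:bc}
Fix $(\bG,F)$ and $e\geq1$. Let $W$ be the Weyl group of an $F$-stable maximal torus. On the character group of this torus $F$ acts as $q\phi$, where $\phi$ has finite order and normalises $W$. Set $n:=e|W\langle\phi\rangle|$ and let $h$ be the sum of $|W|$ and the number of roots. Let $m_0$ be the largest of the finitely many numbers $|\langle\R_{\bL\leq\bP}^\bM(\lambda),\mu\rangle|$, for $F$-stable Levi subgroups $\bL\leq\bM$ of $\bG$ and irreducible $\lambda$ and $\mu$. Choose a prime $r$ larger than each of
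\[6,\quad q,\quad n,\quad 2h^2,\quad 2m_0,\quad|\bG^F|,\quad|\Ze(\bG):\Ze^\circ(\bG)|,\quad|\Ze(\bG^*):\Ze^\circ(\bG^*)|.\]
Set $f:=er$. By Zsigmondy's theorem there is a prime $\ell$ modulo which $q$ has order $f$. Note that $\ell>r$.

For a closed subgroup $\bM$ of $\bG$ let $\wh\bM:=\bM^r$. Let $\tau$ be the automorphism $(g_1,\dots,g_r)\mapsto(g_2,\dots,g_r,g_1)$ of $\wh\bG$. Let $F$ act coordinatewise and set $\wh F:=F\tau$, a Frobenius endomorphism over $\mathbb{F}_q$. When $\bM$ is $F$-stable, write $M:=\bM^F$ and $\wh M:=\wh\bM^{\wh F}$.
\end{notation}

The fixed points of $\tau$ in $\wh M$ form the diagonal copy of $M$. Hence $|\wh M|\equiv|M|\not\equiv0$ modulo $r$. The Glauberman correspondence \cite[Theorems 13.1 and 13.14]{Isa76} is a bijection $\mu\mapsto\wh\mu$ from $\irr(M)$ onto the set of $\tau$-invariant characters in $\irr(\wh M)$. It is characterised by
\begin{equation}\label{eq:Glauberman}
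\wh\mu|_M\in\epsilon_\mu\mu+r\,\mathbb{Z}\irr(M)\qquad\text{for a sign }\epsilon_\mu,
\end{equation}
so it commutes with conjugation by $G$. The following lemma is a weak form of \cite[Theorem 1.2]{Cot26}.

\begin{lem}\label{lem:congruence}
Let $\bL\leq\bM$ be $F$-stable Levi subgroups of $\bG$, and let $\bP$ be a parabolic subgroup of $\bM$ with Levi complement $\bL$. For $\lambda\in\irr(L)$ and $\mu\in\irr(M)$,
\[\big\langle\R_{\wh\bL\leq\wh\bP}^{\wh\bM}(\wh\lambda),\wh\mu\big\rangle\equiv\epsilon_\lambda\epsilon_\mu\big\langle\R_{\bL\leq\bP}^\bM(\lambda),\mu\big\rangle\pmod r.\]
\end{lem}

\begin{proof}
Let $\bY$ and $\wh\bY$ be the varieties attached to $(\bP,F)$ and $(\wh\bP,\wh F)$, with Lefschetz numbers $\tr$ and $\wh\tr$. Then $\tau$ acts on $\wh\bY$, with fixed point variety $\bY$.

Let $(g,l)\in M\times L$ act as the automorphism $\alpha=su$, where $s$ and $u$ are its $p'$-part and $p$-part. Write $\mathcal{L}$ for Lefschetz numbers. As $\tau$ commutes with $\alpha$ and has order prime to $p|G|$, the fixed point formula \cite[Theorem 3.2]{DL76} gives
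\[\mathcal{L}(\alpha\tau,\wh\bY)=\mathcal{L}(u,\wh\bY^{s\tau})=\mathcal{L}(u,\bY^s)=\mathcal{L}(\alpha,\bY).\]
Since $\mathcal{L}(-,\wh\bY)$ is an integer valued virtual character of $\langle\alpha,\tau\rangle$, its values at $\alpha\tau$ and $\alpha$ are congruent modulo $r$. Hence $\wh\tr(g,l)\equiv\tr(g,l)$ modulo $r$.

Now consider the sum \eqref{eq:mult} for $\wh\lambda$ and $\wh\mu$. Its terms are algebraic integers and are constant on the $\tau$-orbits in $\wh M\times\wh L$. Modulo $r$, only the terms indexed by $M\times L$ remain. By \eqref{eq:Glauberman} their sum is congruent to $\epsilon_\lambda\epsilon_\mu$ times the sum \eqref{eq:mult} for $\lambda$ and $\mu$. It remains to cancel $|\wh M||\wh L|\equiv|M||L|\not\equiv0$.
\end{proof}

\begin{lem}\label{lem:hat}
Let $\bM$ be an $F$-stable Levi subgroup of $\bG$.
\begin{enumerate}
\item The $\tau$-stable $f$-split Levi subgroups of $(\wh\bM,\wh F)$ are the groups $\wh\bL$ with $\bL$ $e$-split in $\bM$.
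\item Hypothesis \ref{hyp:large} holds for $(\wh\bM,\wh F)$, $\ell$ and $h$.
\item $\wh\mu\in\E(\wh M,\ell')$ for every $\mu\in\irr(M)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A Levi subgroup of $\bM^r$ is a product of Levi subgroups of $\bM$. It is stable under $\tau$ and $\wh F$ exactly when it equals $\wh\bL$ with $\bL$ $F$-stable. Let $V$ be the complexified cocharacter group of $\Ze^\circ(\bL)$. Then $F$ acts on $V$ as $q\varphi$ with $\varphi^n=1$. For any primitive $e$-th root of unity $\zeta$, the group $\bL$ is $e$-split if and only if every root of $\bM$ vanishing on the $\zeta$-eigenspace of $\varphi$ is a root of $\bL$.

The same criterion applies to $\wh\bL$, with the map $\varphi\tau$ on $V^r$ and a primitive $f$-th root of unity $\xi$. The $\xi$-eigenspace of $\varphi\tau$ is given by $\varphi(v_{i+1})=\xi v_i$ for $i$ modulo $r$. Each coordinate projection maps it onto the $\xi^r$-eigenspace of $\varphi^r$. Since $r$ is prime to $n$ and $e\mid n$, this is the $\zeta$-eigenspace of $\varphi$, where $\zeta$ is the primitive $e$-th root of unity with $\zeta^r=\xi^r$. So the two criteria agree.

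(ii) As $\ell>r$, we have $\ell\in\Gamma(\wh\bG,\wh F)\subseteq\Gamma(\wh\bM,\wh F)$ and $\ell>2h$. An $\wh F$-stable torus $\bS$ lies in an $\wh F$-stable maximal torus $\bT_1\times\dots\times\bT_r$. Each $\bT_i$ is $F^r$-stable, and $F^r$ acts on its character group as $q^r$ times a conjugate of an element of $W\phi^r$. Hence $\wh F^{rn}$ acts as $q^{rn}$, and the order polynomial of $\bS$ is a product of factors $\Phi_k$ with $k\mid rn$. As $\ell\nmid rn$, only $k=f$ gives $\ell\mid\Phi_k(q)$. This is condition (i) of the hypothesis.

Condition (ii) holds because each $\wh F$-orbit of roots meets the first factor. Finally, let $\bK=\bK_1\times\dots\times\bK_r$ be an $\wh F$-stable Levi subgroup. Then $\bK_i=F(\bK_{i+1})$, and the elements of $\wh M$ satisfy $g_i=F(g_{i+1})$. So the first projection embeds $\No_{\wh M}(\bK)/\bK^{\wh F}$ in $\No_\bG(\bK_1)/\bK_1$, a group of order at most $|W|$.

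(iii) The character $\mu$ occurs in some $\R_\bT^\bM(\theta)$. By Lemma \ref{lem:congruence} and $r>m_0$, the character $\wh\mu$ occurs in $\R_{\wh\bT}^{\wh\bM}(\wh\theta)$. Now $\wh\theta$ is a $\tau$-invariant character of $\wh T=T\times[\wh T,\tau]$, so its order divides $|T|<\ell$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:proofB}

We keep Notation \ref{not:bc}. By Lemma \ref{lem:hat}, Proposition \ref{prop:large} applies to all the characters $\wh\mu$.

\begin{proof}[Proof of Theorem \ref{thm:B}]
(i) By Lemma \ref{lem:congruence} and Proposition \ref{prop:large} (i), the residue of $\langle\R_{\bL\leq\bP}^\bG(\lambda),\chi\rangle$ modulo $r$ does not depend on $\bP$. Since $r>2m_0$, neither does the integer itself.

(ii) Let $(\bL,\lambda)$ and $(\bM,\mu)$ be $e$-pairs. Lemma \ref{lem:congruence} and $r>m_0$ give
\begin{equation}\label{eq:up}
(\bL,\lambda)\ll_e(\bM,\mu)\ \Longrightarrow\ (\wh\bL,\wh\lambda)\ll_f(\wh\bM,\wh\mu).
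\end{equation}
The integer $m$ in Proposition \ref{prop:large} (iii) is not divisible by $r$, because $0<m^2\leq2h<r$. So the same lemma gives
\begin{equation}\label{eq:down}
(\wh\bL,\wh\lambda)\ll_f(\wh\bM,\wh\mu)\text{ with }\wh\lambda\text{ $f$-cuspidal}\ \Longrightarrow\ (\bL,\lambda)\leq_e(\bM,\mu).
\end{equation}

We claim that $\wh\mu$ is $f$-cuspidal whenever $\mu$ is $e$-cuspidal. By Proposition \ref{prop:large} (ii), the $f$-cuspidal pairs below $(\wh\bM,\wh\mu)$ form one $\wh M$-orbit. This orbit is $\tau$-stable and has length prime to $r$, so it contains a $\tau$-fixed pair. By Lemma \ref{lem:hat} (i) that pair is $(\wh\bL,\wh\lambda)$ for an $e$-pair $(\bL,\lambda)$. Then $(\bL,\lambda)\leq_e(\bM,\mu)$ by \eqref{eq:down}. If $\mu$ is $e$-cuspidal, this forces $\bL=\bM$, and the claim follows.

Now let $(\bL,\lambda)$ and $(\bL',\lambda')$ be $e$-cuspidal pairs below $(\bG,\chi)$ for $\ll_e$. By the claim and \eqref{eq:up}, their images are $f$-cuspidal pairs below $(\wh\bG,\wh\chi)$. Thus $(\bL,\lambda)\leq_e(\bG,\chi)$ by \eqref{eq:down}, and the two images are $\wh G$-conjugate. The elements conjugating one image to the other form a $\tau$-stable coset of a subgroup of $\wh G$. This coset has size prime to $r$, so it contains an element of $G$. That element conjugates $(\bL,\lambda)$ to $(\bL',\lambda')$.

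If $\lambda''$ is a constituent of $\sR_\bL^\bG(\chi)$, then an $e$-cuspidal pair below $(\bL,\lambda'')$ is conjugate to $(\bL,\lambda)$ and so equals $(\bL,\lambda'')$. Hence $\lambda''$ is $\No_\bG(\bL)^F$-conjugate to $\lambda$. By (i), $\sR_\bL^\bG(\chi)$ is $\No_\bG(\bL)^F$-invariant. This proves (ii), and the partition of $\irr(\bG^F)$ follows.

(iii) By \cite[Proposition 1.10]{CE99}, $e$-cuspidal characters are $e$-Jordan-cuspidal. Conversely, suppose that $\chi\in\E(\bG^F,[s])$ is not $e$-cuspidal. By (ii) there is a proper $e$-split $\bL$ with $\sR_\bL^\bG(\chi)(1)\neq0$. The regular character of $\bL^F$ is a linear combination of characters $\R_\bT^\bL(\theta)$. So $\chi$ occurs in $\R_\bT^\bG(\theta)$ for some maximal torus $\bT\leq\bL$, and $\bT_{\Phi_e}$ is not central in $\bG$.

Take a dual torus $\bT^*\leq\Ce^\circ_{\bG^*}(s)$ such that $\theta$ corresponds to $s$. By \cite[Theorem 11.5.1]{DM20}, the Jordan correspondent of $\chi$ lies over a constituent of $\R_{\bT^*}^{\Ce^\circ_{\bG^*}(s)}(1)$. If $\chi$ were $e$-Jordan-cuspidal, this constituent would be $e$-cuspidal. Then $\bT^*_{\Phi_e}\leq\Ze^\circ(\Ce^\circ_{\bG^*}(s))_{\Phi_e}=\Ze^\circ(\bG^*)_{\Phi_e}$, and by duality $\bT_{\Phi_e}$ would be central, a contradiction.
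\end{proof}

\section{Blocks and $e$-Harish-Chandra series}\label{sec:blocks}

We drop Notation \ref{not:bc}. In this section $\ell$ is any prime dividing $\Phi_e(q)$.

\subsection{Two lemmas on blocks}

The first lemma transfers central elements from $\cO\bG^F$ to $\cO\bL^F$, in the manner of Brou\'e's perfect characters \cite{Bro90}.

\begin{lem}\label{lem:central}
Let $\bL$ be $e$-split and let $\lambda,\lambda'\in\irr(\bL^F)$ lie in the same block. If $\R_\bL^\bG(\lambda)\in\mathbb{Z}\irr(B)$ and $\R_\bL^\bG(\lambda')\in\mathbb{Z}\irr(B')$ for blocks $B$ and $B'$, then $B=B'$.
\end{lem}

\begin{proof}
The function $\beta:=|\bG^F|^{-1}\sum_{\chi\in\irr(B)}\chi(1)\chi$ gives the coefficients of the block idempotent of $B$. So it takes values in $\cO$ and vanishes on $\ell$-singular elements. The Brauer character table is invertible over $\cO$, and Brauer characters are integral combinations of restrictions of ordinary characters. Hence $\beta=d^1\psi$ for an $\cO$-linear combination $\psi$ of characters. By (R4), $\sR_\bL^\bG(\beta)=d^1\,\sR_\bL^\bG(\psi)$ takes values in $\cO$. With the sign from (R2), the element
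\[z:=\pm|\bG^F:\bL^F|_p\sum_{l\in\bL^F}\sR_\bL^\bG(\beta)(l)\,l^{-1}\]
therefore lies in the centre of $\cO\bL^F$. For $\mu\in\irr(\bL^F)$, adjunction and (R2) give
\[\frac{\mu(z)}{\mu(1)}=\frac{|\bG^F|\,\langle\beta,\R_\bL^\bG(\mu)\rangle}{\R_\bL^\bG(\mu)(1)}=\frac{\sum_{\chi\in\irr(B)}\langle\chi,\R_\bL^\bG(\mu)\rangle\chi(1)}{\R_\bL^\bG(\mu)(1)}.\]
This equals $1$ for $\mu=\lambda$, and it equals $0$ for $\mu=\lambda'$ if $B'\neq B$. The central characters of $\lambda$ and $\lambda'$ agree modulo $\mathfrak{p}$, so $B'=B$.
\end{proof}

The second lemma lets us remove the $\ell$-part of the component group of the centre.

\begin{lem}\label{lem:embedding}
There is an embedding $\bG\leq\bG_1$ as in {\rm(R6)} such that $|\Ze(\bG_1):\Ze^\circ(\bG_1)|$ is prime to $\ell$ and every $\ell$-block of $\bG^F$ is $\bG_1^F$-stable.
\end{lem}

\begin{proof}
Let $A$ be the Sylow $\ell$-subgroup of $\Ze([\bG,\bG])$ and let $\bS$ be an $F$-stable maximal torus of $\bG$. Set $\bG_1:=(\bG\times\bS)/\{(a,a^{-1})\mid a\in A\}$. The component group of $\Ze(\bG_1)$ is $\Ze(\bG)/A\Ze^\circ(\bG)$, which is an $\ell'$-group. By Lang's theorem, the image of $\bG^F\times\bS^F$ has index $|A^F|$ in $\bG_1^F$. So $\bG_1^F/\bG^F\Ze(\bG_1)^F$ is an abelian $\ell$-group.

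Every block of $\bG^F$ contains some $\chi\in\E(\bG^F,\ell')$ \cite[Theorem 9.12]{CE04}. It is enough to show that the stabiliser $I$ of $\chi$ is $\bG_1^F$. Let $\chi$ occur in $\R_\bT^\bG(\theta)$, set $\bT_1:=\bT\Ze^\circ(\bG_1)$, and extend $\theta$ to a character $\theta_1$ of $\bT_1^F$ of order prime to $\ell$. By (R6), some constituent $\chi_1$ of $\R_{\bT_1}^{\bG_1}(\theta_1)$ lies over $\chi$.

Suppose that $I\neq\bG_1^F$. Then $\bG_1^F/I$ has a linear character $\eta$ of order $\ell$, and $\chi_1\eta=\chi_1$ because $\chi_1$ is induced from $I$. By (R4), $\chi_1$ occurs in $\R_{\bT_1}^{\bG_1}(\theta_1\eta)$. But $\bG_1^F=\bG^F\bT_1^F$, so the character $\theta_1\eta$ of $\bT_1^F$ has order divisible by $\ell$. This contradicts $\chi_1\in\E(\bG_1^F,\ell')$.
\end{proof}

\subsection{Each series lies in one block}

\begin{prop}\label{prop:oneblock}
For every $e$-pair $(\bL,\lambda)$ of $\bG$, the irreducible constituents of $\R_\bL^\bG(\lambda)$ lie in a single $\ell$-block.
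\end{prop}

\begin{proof}
We argue by induction on the number of roots of $\bG$. Theorem \ref{thm:B} (ii) shows that
\begin{equation}\label{eq:inside}
\R_\bL^\bG(\mu)\in\mathbb{Z}\E(\bG^F,(\bK,\kappa))\qquad\text{whenever $(\bK,\kappa)\ll_e(\bL,\mu)$ is $e$-cuspidal.}
\end{equation}
So it is enough to treat $e$-cuspidal pairs $(\bL,\lambda)$ with $\bL\neq\bG$. For such a pair write $\E:=\E(\bG^F,(\bL,\lambda))$ and $N:=\No_\bG(\bL)^F$, and let $\nu$ be the sum of the distinct $N$-conjugates of $\lambda$. By Theorem \ref{thm:B},
\begin{equation}\label{eq:multiple}
\sR_\bL^\bG(\chi)=m_\chi\nu\quad\text{with }m_\chi\neq0,\qquad\text{for all }\chi\in\E.
\end{equation}

\emph{Step 1: we may assume that $\ell\nmid|\Ze(\bG):\Ze^\circ(\bG)|$.}
The group $\bG_1$ of Lemma \ref{lem:embedding} has as many roots as $\bG$. Suppose that the proposition holds for $\bG_1$. The subgroup $\bL_1:=\bL\Ze^\circ(\bG_1)$ is $e$-split, and $\bL_1^F/\bL^F\simeq\bG_1^F/\bG^F$ is abelian. Fix $\lambda_1\in\irr(\bL_1^F)$ over $\lambda$.

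Let $\chi\in\E$ and let $\chi_1\in\irr(\bG_1^F)$ lie over $\chi$. By Clifford's theorem, (R6) and \eqref{eq:multiple}, the restriction of $\sR_{\bL_1}^{\bG_1}(\chi_1)$ to $\bL^F$ is a non-zero multiple of $\sum_{t\in\bL_1^F}\nu^t$. Hence $\sR_{\bL_1}^{\bG_1}(\chi_1)$ has a constituent over $\lambda$. This constituent is $\lambda_1\eta$ for a linear character $\eta$ of $\bG_1^F/\bG^F$. By (R4), $\chi_1\eta^{-1}$ occurs in $\R_{\bL_1}^{\bG_1}(\lambda_1)$.

The block that contains the constituents of $\R_{\bL_1}^{\bG_1}(\lambda_1)$ thus covers $\bl(\chi)$ for every $\chi\in\E$. By Lemma \ref{lem:embedding} it covers only one block. So the proposition holds for $\bG$, and we may replace $\bG$ by $\bG_1$.

\emph{Step 2: if $d^x\nu\neq0$ for some $\ell$-element $x\in\bL^F\setminus Z_\bG$, then $\E$ lies in one block.}
The group $\bH:=\Ce^\circ_\bG(x)$ has fewer roots than $\bG$, and $\bM:=\Ce^\circ_\bL(x)=\Ce_\bH(\Ze^\circ(\bL)_{\Phi_e})$ is $e$-split in $\bH$. Choose $\mu\in\irr(\bM^F)$ with $\langle d^x\nu,\mu\rangle\neq0$. By induction, $\R_\bM^\bH(\mu)\in\mathbb{Z}\irr(c)$ for a block $c$ of $\bH^F$. For every $\chi\in\E$, (R5) and \eqref{eq:multiple} give
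\[\langle d^x\chi,\R_\bM^\bH(\mu)\rangle=m_\chi\langle d^x\nu,\mu\rangle\neq0.\]
By Lemma \ref{lem:Brauer}, $\bl(\chi)=\tilde c^{\,\bG^F}$, which does not depend on $\chi$.

\emph{Step 3: if $\lambda$ is trivial on $Z_\bG$, then $\E$ lies in one block.}
As $\bL$ is proper and $e$-split, $\Phi_e(q)$ divides $|\Ze^\circ(\bL)^F:\Ze^\circ(\bG)^F|$. By Step 1 we have $Z_\bG=\Ze^\circ(\bG)^F_\ell$. So $Z_\bL/Z_\bG$ is a non-trivial $\ell$-group, and a Sylow $\ell$-subgroup of $N$ fixes a non-trivial element $xZ_\bG$ of it. The $N$-orbit $\Omega$ of $xZ_\bG$ has length prime to $\ell$.

Let $\theta$ be the linear character of $Z_\bL/Z_\bG$ under $\lambda$. Then $\nu(x)$ is a positive multiple of $\sum_{w\in\Omega}\theta(w)$. The terms of this sum are roots of unity of $\ell$-power order, so it is congruent to $|\Omega|$ modulo $\mathfrak{p}$. Thus $\nu(x)\neq0$ and Step 2 applies.

\emph{Step 4: the remaining case.}
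By Step 2 we may assume that $\nu$ is supported on elements whose $\ell$-part lies in $Z_\bG$. By (R4) the same holds for $\R_\bL^\bG(\nu)$, which is a positive multiple of $\R_\bL^\bG(\lambda)$.

Let $\mathcal{S}$ be the set of irreducible characters in $\bl(\lambda)$ that are trivial on $Z_\bG$. For $\mu\in\mathcal{S}$, the character in any $e$-cuspidal pair below $(\bL,\mu)$ is trivial on $Z_\bG$, by (R4). So Step 3 and \eqref{eq:inside} show that $\R_\bL^\bG(\mu)$ lies in a single block. By Lemma \ref{lem:central}, this is the same block $B$ for all $\mu\in\mathcal{S}$.

Every irreducible Brauer character of $\bL^F$ factors through $\bL^F/Z_\bG$. Hence $d^1\lambda$ is a linear combination of functions $d^1\mu$ with $\mu\in\irr(\bL^F/Z_\bG)$. After projecting onto $\bl(\lambda)$, we may take all these $\mu$ in $\mathcal{S}$. By (R4),
\[d^1\R_\bL^\bG(\lambda)\in\mathbb{C}\irr(B).\]

Let $\xi$ be the component of $\R_\bL^\bG(\lambda)$ in a block other than $B$. We have shown that $d^1\xi=0$. All constituents of $\xi$ lie over the same character of $Z_\bG$, so $d^z\xi=0$ for every $z\in Z_\bG$. For every other $\ell$-element $x$ we have $d^x\R_\bL^\bG(\lambda)=0$, and hence $d^x\xi=0$ by Lemma \ref{lem:Brauer}. Thus $\xi=0$ and $\E\subseteq\irr(B)$.
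\end{proof}

\subsection{Proofs of Theorems \ref{thm:C} and \ref{thm:A}}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The block $B:=\R_\bL^\bG(b)$ exists by Proposition \ref{prop:oneblock} and Lemma \ref{lem:central}. It is unique by (R2).

Assume that $\bL^F=\Ce_{\bG^F}(Z_\bL)$, which holds for $\ell\in\Gamma(\bG,F)$ by Lemma \ref{lem:good} (ii). Then $b^X$ is defined for all $\bL^F\leq X\leq\bG^F$ \cite[Theorem 4.14]{Nav98}. We prove $B=b^{\bG^F}$ by induction on $\dim\bG$. If $Z_\bL=Z_\bG$, then $\bL^F=\bG^F$, so $\bL=\bG$ and there is nothing to prove. Otherwise choose $x\in Z_\bL\setminus Z_\bG$, and set $\bH:=\Ce^\circ_\bG(x)$ and $c:=\R_\bL^\bH(b)$. By induction $c=b^{\bH^F}$.

Write $1_b$, $1_c$ and $1_{\tilde c}$ for the block idempotents over $\cO/\mathfrak{p}$, and $\mathrm{Br}$ for the Brauer homomorphism of $Z_\bL$. We have $\mathrm{Br}(1_c)1_b=1_b$. Also $1_{\tilde c}1_c=1_c$, because only $\tilde c$ covers $c$. Hence $\mathrm{Br}(1_{\tilde c})1_b=1_b$, that is, $\tilde c=b^{\Ce_{\bG^F}(x)}$. It remains to show that $B=\tilde c^{\,\bG^F}$.

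Take $\lambda\in\irr(b)$. Let $\gamma$ be the class function of $\bL^F$ with $\gamma(xy)=\lambda(y)$ for $\ell$-regular $y$, and with value $0$ elsewhere. It is a translate of $d^1\lambda$ by a central element, so $\gamma\in\mathbb{C}\irr(b)$ and $\R_\bL^\bG(\gamma)\in\mathbb{C}\irr(B)$. By (R5), every class function $\psi$ of $\bG^F$ satisfies
\[\langle\psi,\R_\bL^\bG(\gamma)\rangle=\langle d^x\,\sR_\bL^\bG(\psi),\lambda\rangle=\langle d^x\psi,\R_\bL^\bH(\lambda)\rangle.\]
If $\psi$ is the characteristic function of the class of $x$, the right hand side is $\R_\bL^\bH(\lambda)(1)/|\bH^F|\neq0$. So both sides are non-zero for some irreducible $\psi$. The left hand side shows that $\bl(\psi)=B$. The right hand side and Lemma \ref{lem:Brauer} show that $\bl(\psi)=\tilde c^{\,\bG^F}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
By Theorem \ref{thm:B}, the $e$-Harish-Chandra series partition $\irr(\bG^F)$. Let $(\bL,\lambda)$ be $e$-cuspidal with $\lambda\in\E(\bL^F,[t])$. Its series lies in $\E(\bG^F,[t])$ by (R3), and in the block $\R_\bL^\bG(\bl(\lambda))$ by Theorem \ref{thm:C}. So it is contained in $\E(\bG^F,B,[s])$ if $t$ is $\bG^{*F^*}$-conjugate to $s$ and $\R_\bL^\bG(\bl(\lambda))=B$. Otherwise it is disjoint from that set.
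\end{proof}

\begin{rmk}
Let $E:=\{e\geq1\mid\ell\text{ divides }\Phi_e(q)\}$ and let $\bL$ be the centraliser of a $\Phi_E$-torus. By centralising its Sylow subtori one at a time, we reach $\bL$ from $\bG$ through a chain in which each term is $e$-split in the previous one, for some $e\in E$. By (R1), the first assertion of Theorem \ref{thm:C} holds for $\bL$ and a suitable parabolic subgroup. By \cite{Cot26} it then holds for every parabolic subgroup with Levi complement $\bL$.
\end{rmk}

\section{Counting characters in $e$-Harish-Chandra series}\label{sec:count}

Write $l(B)$ for the number of irreducible Brauer characters of a block $B$. If $B$ has abelian defect groups, the blockwise Alperin Weight Conjecture says that $l(B)=l(B')$, where $B'$ is the Brauer correspondent of $B$ \cite{Alp87}. We use only this case.

\begin{prop}\label{prop:count}
Assume the blockwise Alperin Weight Conjecture. Let $e\geq1$, let $\bM$ be $e$-split in $\bG$, and let $\bM^F\leq X\leq\No_\bG(\bM)^F$. Every $e$-cuspidal pair $(\bL,\lambda)$ of $\bM$ satisfies
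\[\big|\irr\big(X\mid\E(\bM^F,(\bL,\lambda))\big)\big|=\big|\irr(\No_X(\bL)\mid\lambda)\big|.\]
\end{prop}

\begin{proof}
We return to Notation \ref{not:bc}, so $\ell$ is the auxiliary prime and $\ell-1>h^2$. By Section \ref{sec:proofB}, the pair $(\wh\bL,\wh\lambda)$ is $f$-cuspidal. Set
\[\wh X:=\wh MX,\qquad\wh N:=\No_{\wh X}(\wh\bL),\qquad Z:=Z_{\wh\bL},\qquad\wh\E:=\E(\wh M,(\wh\bL,\wh\lambda)),\qquad b:=\bl(\wh\lambda)^{\wh M}.\]
The indices $|\wh X:\wh M|$ and $|\wh N:\wh L|$ are at most $h$. Proposition \ref{prop:large} gives $\wh\E=\irr(b)\cap\E(\wh M,\ell')$, so $|\wh\E|=l(b)$ by Lemma \ref{lem:good} (iii).

The group $\wh M$ is the centraliser in $\wh X$ of the normal $\ell$-subgroup $Z_{\wh\bM}$. Hence $B:=b^{\wh X}$ is the only block of $\wh X$ covering $b$ \cite[Theorem 9.19 and Lemma 9.20]{Nav98}. As in the proof of Proposition \ref{prop:large} (ii), $B$ has the abelian defect group $Z$, and its Brauer correspondent is the only block of $\wh N$ covering $\bl(\wh\lambda)$. The Brauer characters of that block are the restrictions of the characters in $\irr(\wh N\mid\wh\lambda)$, which have defect zero as characters of $\wh N/Z$. The weight conjecture therefore gives
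\begin{equation}\label{eq:awc}
l(B)=|\irr(\wh N\mid\wh\lambda)|\leq h.
\end{equation}

Next we show that $l(B)=|\irr(\wh X\mid\wh\E)|$. Let $\mathcal{G}$ be the group of automorphisms of the $|\wh G|$-th cyclotomic field that fix the roots of unity of order prime to $\ell$. It is cyclic, as $\ell$ is odd. It permutes the rows of the generalised decomposition matrix of $B$, which is square and invertible. It also permutes the columns, sending a column $(x,\varphi)$ to a column $(x^k,\varphi)$ with $k$ prime to $\ell$. By Brauer's permutation lemma, the two actions have the same orbit lengths.

The $l(B)$ columns with $x=1$ are fixed. If $x\neq1$, then $\No_{\wh G}(\langle x\rangle)$ normalises the Levi subgroup $\Ce^\circ_{\wh\bG}(x)$, so it induces at most $h$ automorphisms of $\langle x\rangle$. The orbit of such a column has length at least $(\ell-1)/h>h$. Thus $\mathcal{G}$ fixes exactly $l(B)$ characters in $\irr(B)$, and its other orbits are longer than $h$. The case $X=M$ gives the same statement for $b$. By Proposition \ref{prop:large} (i) and the equality $|\wh\E|=l(b)$, the $\mathcal{G}$-fixed characters of $b$ are exactly those in $\wh\E$.

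For $\mu\in\wh\E$, the subset $\irr(\wh X\mid\mu)$ of $\irr(B)$ is $\mathcal{G}$-stable of size at most $h$, so it is fixed pointwise. Conversely, let $\vartheta\in\irr(B)$ be $\mathcal{G}$-fixed and lie over $\mu\in\irr(b)$. All $\mathcal{G}$-conjugates of $\mu$ lie under $\vartheta$, so there are at most $h$ of them. Hence $\mu$ is fixed and $\mu\in\wh\E$. Together with \eqref{eq:awc}, this gives
\[|\irr(\wh X\mid\wh\E)|=l(B)=|\irr(\wh N\mid\wh\lambda)|<r.\]

Both sets are $\tau$-stable and have fewer than $r$ elements, so $\tau$ fixes them pointwise. The case $X=M$, with \eqref{eq:up} and \eqref{eq:down}, shows that $\wh\E=\{\wh\mu\mid\mu\in\E(M,(\bL,\lambda))\}$. The groups of $\tau$-fixed points in $\wh X$ and $\wh N$ are $X$ and $\No_X(\bL)$. Finally, the Glauberman correspondence and its inverse preserve the relation of lying over a character of a $\tau$-stable normal subgroup \cite[Theorem 13.29]{Isa76}. So the correspondence identifies our two sets with those in the statement.
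\end{proof}

We finish with the cancellation of chains used by Rossi in the proof of \cite[Theorem F]{Ros22}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
The first assertion is the case $\bM=\bG$ of Proposition \ref{prop:count}. Now let $\ell\mid\Phi_e(q)$ and let $\sigma$ be a chain, possibly of length $0$. By Theorem \ref{thm:B} and Clifford's theorem, each $\vartheta\in\irr(\bG_\sigma^F)$ lies over some $\mu\in\E(\bL(\sigma)^F,(\bL,\lambda))$, for an $e$-cuspidal pair $(\bL,\lambda)$ that is unique up to $\bG_\sigma^F$-conjugacy. By \eqref{eq:inside}, $\R_{\bL(\sigma)}^\bG(\bl(\mu))=\R_\bL^\bG(\bl(\lambda))$. Proposition \ref{prop:count}, applied with $X=\bG_\sigma^F$, therefore gives
\[\sum_\sigma(-1)^{|\sigma|}\kk(B_\sigma)=\sum_{(\sigma,\bL,\lambda)}(-1)^{|\sigma|}\big|\irr(\No_{\bG_\sigma^F}(\bL)\mid\lambda)\big|.\]
The left sum is over all $\bG^F$-classes of chains. The right sum is over the $\bG^F$-classes of triples in which $(\bL,\lambda)$ is $e$-cuspidal, $\bL\leq\bL(\sigma)$ and $\R_\bL^\bG(\bl(\lambda))=B$.

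The triples with $\bL=\bG$ contribute $\kk_{\rm c}(B)$. For any other triple, remove $\bL$ from $\sigma$ if $\bL=\bL(\sigma)$, and append it otherwise. This is a $\bG^F$-equivariant involution that changes the parity of $|\sigma|$ and preserves $\No_{\bG_\sigma^F}(\bL)$. So these triples cancel. The chain of length $0$ contributes $\kk(B)$ to the left sum, and the formula follows.
\end{proof}

\end{document}
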